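\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\R}{{\bf R}}
\newcommand{\cC}{{\cal C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Fisher--Hartwig Formulas for Hermitian and Positive Hermitian Matrices with Independent Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Laplace transform of a linear statistic with logarithmic singularities and jumps is studied for Wigner matrices and for sample covariance matrices with a hard edge. The entries are sub-Gaussian and may be discrete. The transform is shown to be asymptotic to its Gaussian counterpart times an explicit constant which involves only the fourth cumulant. This gives the asymptotics of all positive moments of a random determinant. For example, the mean absolute determinant of a random $N\times N$ matrix of signs is asymptotic to $\sqrt2\,e^{1/4}(N/e)^{N/2}$.
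\end{abstract}

\section{Introduction}

Suppose that $\lambda_1,\ldots,\lambda_N$ are the eigenvalues of a random Hermitian matrix. The distribution of a linear statistic $\sum F(\lambda_i)$ is described by its transform $\E\exp\sum F(\lambda_i)$. For the classical complex ensembles the transform is a determinant, and theorems of Szeg\H{o} type give its asymptotics. At the hard edge of the positive Hermitian ensembles this was carried out by Basor \cite{B}; see also \cite{BE}.

Two of the most important statistics, the logarithm of the characteristic polynomial and the number of eigenvalues in an interval, are not smooth. They are special cases of
\be\label{symbol}
F(x)=u(x)+\sum_{j=1}^m\left(\gamma_j\log|x-E_j|+\theta_j{\bf 1}_{x<E_j}\right),
\ee
where $u$ is smooth. For such $F$ the Szeg\H{o} formula gives way to a Fisher--Hartwig formula, which contains a power of $N$ and a nontrivial constant. These formulas are known for the Gaussian and Laguerre unitary ensembles \cite{K,BWW,C,CG}, and they were recently obtained for the circular $\beta$-ensembles \cite{CMNN}.

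Much less is known when the matrix has independent entries that are not Gaussian. There are central limit theorems for smooth statistics \cite{LP} and for the logarithm of the determinant \cite{NV,BM}. These do not determine the transform in the singular case, because the expectation is carried by events whose probability tends to zero. The exponential growth rate of determinants was found in \cite{BBM}, and exponential moments of regularized logarithms were estimated in \cite{BLZ}. As far as we know, exact asymptotics have been available only when $\exp\sum F(\lambda_i)$ is a polynomial in the entries. The closest results are those of G\"otze and K\"osters \cite{GK,Ko} for two characteristic polynomials, those of T.~Shcherbina \cite{S1,S2} for an even number of them in the complex case, and the formulas for the fourth and sixth moments of a determinant \cite{NRR,BLP}.

We treat all symbols (\ref{symbol}) with $\gamma_j\ge0$, real $\theta_j$ and singularities inside the spectrum or at a hard edge. Let $\kappa$ be the fourth cumulant of the real variables that make up the matrix, let $\beta=1$ for real and $\beta=2$ for complex matrices, and let $\E_0$ refer to Gaussian entries. For Wigner matrices with limiting spectrum $[-2,2]$ we prove that
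\be\label{main}
\frac{\E\exp\sum F(\lambda_i)}{\E_0\exp\sum F(\lambda_i)}\longrightarrow
\exp\left\{\frac{\kappa}{\beta}\left(\hat F_2^2+\hat F_4\right)\right\},\qquad
\hat F_k=\frac1\pi\int_0^\pi F(2\cos t)\cos kt\,dt .
\ee
There is a similar formula for positive matrices, and both are stated in Theorem \ref{final}. No density is assumed for the entries. For $\beta=2$ the known Gaussian results turn (\ref{main}) into a complete Fisher--Hartwig formula. For $\beta=1$ we obtain the ratio in the same generality, but we evaluate the denominator only for the determinant of a square matrix.

In Section 2 we show that the resolvent stays under control when the probability measure is weighted by $\exp\sum F(\lambda_i)$. The reason is that the weight changes by at most a power of $N$ when one row is changed. In Section 3 we find the distribution of smooth statistics in the weighted Gaussian ensembles. In Section 4 we deform the law of the entries and show that the deformation affects the weighted expectation only through the traces of the second and fourth powers.

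Several of the tools are borrowed. Replacing entries one at a time goes back, in this setting, to \cite{TV,EYY}, cumulant expansions are used in \cite{LP}, and the gain from an unmatched index appears in \cite{SX}. In Section 3 we use the loop equations of \cite{J}, the way of taking moments in them from \cite{BMP}, and transport of eigenvalues as in \cite{BFG}. The use of a logarithmically divergent variance to work at a fixed energy comes from \cite{BEYY}.

\section{Preliminaries}

We handle the two kinds of matrices together by indexing the rows of a Hermitian matrix $H$ by the vertices of a graph. In case (a) there are $N$ vertices, any two are joined by an edge, and each carries a loop. In case (b) there are two classes of vertices, of sizes $N$ and $N+\nu$ with $\nu\ge0$ a fixed integer, and the edges join vertices of different classes. On edges ($a<b$) and loops put
\[
H_{ab}=\overline{H_{ba}}=\frac{x_{ab}+ix'_{ab}}{\sqrt{\beta N}},\qquad
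H_{aa}=\sqrt{\frac{2}{\beta N}}\,x_{aa},
\]
where $x'_{ab}$ is absent if $\beta=1$. All other entries vanish. We call the real variables $x_{ab},x_{ab}',x_{aa}$ the coordinates and collect them in a vector $x=(x_\alpha)$.

In case (b) we have $H=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$, and the spectrum consists of $\pm\sigma_1,\ldots,\pm\sigma_N$ and $\nu$ zeros, where the $\sigma_i^2$ are the eigenvalues of $YY^*$. We omit these $\nu$ zeros from the sum $\tr f=\sum f(\lambda)$, and we take all weights $f$ to be even. Thus $\tr f$ has $n=pN$ terms, with $p=1$ in case (a) and $p=2$ in case (b). The number of coordinates is $d=\beta pN^2/2+O(N)$, and $\tr H^2=2|x|^2/(\beta N)$. We set
\[
\xi=\frac{|x|^2-d}{\sqrt{2d}} .
\]

Fix $L\ge2$. Let $\cC$ be the class of laws $\P$ under which the coordinates are independent, with mean $0$, variance $1$ and $\E\exp(x_\alpha^2/L^2)\le2$. The standard Gaussian law is $\P_0$. We use the following standard bounds \cite{V}, which are uniform on $\cC$. For some $K=K(L)\ge3$ and all large $N$,
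\be\label{tails}
\P(\|H\|>K)\le e^{-N},\qquad \P(|\xi|>t)\le2e^{-c\min(t^2,\,tN)} .
\ee
Also, a quadratic form in the coordinates with matrix $M$ deviates from its mean by more than $t\|M\|_{HS}$ with probability at most $Ce^{-ct}$ (the Hanson--Wright inequality).

Fix an even $\chi\in C_c^\infty$ with $0\le\chi\le1$, equal to $1$ on $[-K,K]$ and supported in $[-2K,2K]$. Let $\rho$ be the semicircle law on $[-2,2]$. Define the polynomials $C_k$ by $C_k(2\cos t)=2\cos kt$, and put
\[
V(g,F)=\frac{2p}{\beta}\sum_{k\ge1}k\,\hat g_k\hat F_k .
\]

We first work with symbols that have been smoothed slightly below the eigenvalue spacing. Let $\delta>0$ be a small absolute constant, to be fixed in Section 4, and let $y_0=N^{-1-\delta}$. Let $S$ be a set of boundedly many points in a fixed compact subset of $(-2,2)$, with $0\in S$ and with $S=-S$ in case (b). Put $r(x)=\operatorname{dist}(x,S)$ and consider the bounds
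\be\label{T}
|f(x)|\le C(1+|\log(r(x)+y)|),\qquad |f^{(k)}(x)|\le C_k'(r(x)+y)^{-k}\quad(k\ge1).
\ee
A real function $f$, depending on $N$, is {\em mild} if (\ref{T}) holds with $y=1/N$. It is {\em tame} if the points of $S$ are a fixed distance apart and
\begin{enumerate}
\item[(i)] (\ref{T}) holds with $y=y_0$;
\item[(ii)] $f(x)-\gamma\log|x-i|$ has total variation $O(\log N)$ for some bounded $\gamma$;
\item[(iii)] there is a mild $f^\circ$ with $f\le f^\circ+C$, and with $f=f^\circ$ where $r(x)\ge C/N$.
\end{enumerate}
Tameness is preserved by doubling $f$, by adding a function in $C_c^\infty$, and by the small changes of variable used in Section 3. Our estimates hold for large $N$ and depend on $f$ only through the constants above. We write $\P^f$ for the probability measure proportional to $e^{\tr f}\,d\P$, and $G(z)=(H-z)^{-1}$.

\begin{lemma}\label{resolvent}
Let $f$ be tame, $\P\in\cC$ and $0<\ep<1/10$. With $\P^f$-probability at least $1-\exp(-N^{\ep/2})$ we have $\max|x_\alpha|\le N^\ep$ and
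\be\label{Gbound}
\max_{a,b}|G_{ab}(E+iy)|\le C\log N\qquad(|E|\le2,\ N^{-1+3\ep}\le y\le1).
\ee
Each moment of $|x|$ under $\P^f$ is bounded by a power of $N$.
\end{lemma}
Proof: Let $H^{(a)}$ be $H$ with the vertex $a$ deleted, and let $x_{(a)}$ be the vector of coordinates at $a$. By interlacing, the function in (ii) changes its trace by $O(\log N)$ when $H$ is replaced by $H^{(a)}$. Moreover $|\det(H-i)/\det(H^{(a)}-i)|=|G_{aa}(i)|^{-1}$ lies between $1$ and $C(1+|x_{(a)}|)^2$. Hence
\be\label{row}
|\tr f(H)-\tr f(H^{(a)})|\le C\log N+C\log(1+|x_{(a)}|).
\ee
So under $\P^f$ the conditional law of $x_{(a)}$, given the other coordinates, has density at most $N^C(1+|x_{(a)}|)^C$ with respect to its law under $\P$. This proves the statements about $x$. It also shows that the Hanson--Wright inequality for one row, with $t=N^\ep$, remains valid under $\P^f$.

Let $z=E+iy$ and let $s$ be the average of all the $G_{aa}(z)$. Deleting a vertex changes a partial trace of $G$ by $O(1/y)$. In case (b) the traces of $G$ over the two classes differ by $\nu/z$. Apply Schur's formula and the identity $\|G^{(a)}\|_{HS}^2=y^{-1}\Im\sum_bG^{(a)}_{bb}$. With the required probability we obtain
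\[
-1/G_{aa}=z+s+e_a,\qquad |e_a|\le e:=CN^{-\ep/2}(1+|s|)^{1/2},
\]
for all $a$ and all $z$ in a grid of mesh $N^{-10}$, and hence in the whole domain.

If $|s|$ exceeded a large constant, then every $|G_{aa}|$ would be at most $1$, which is impossible. So $|s|\le C$ and $e=o(1)$. If $|z+s|\ge10e$, averaging over $a$ gives $|s|\ge1/(2|z+s|)$, so that $|z+s|\ge c$. Since $|z+s|\ge1$ at $y=1$, continuity gives $|z+s|\ge c$ throughout. Thus $|G_{aa}|\le C$. Finally
\be\label{mono}
|\partial_yG_{ab}|\le y^{-1}(\Im G_{aa}\,\Im G_{bb})^{1/2},
\ee
and integration from $y=1$ gives (\ref{Gbound}).

\medskip
For a list $A$ of coordinates let $\partial_A$ be the corresponding partial derivative, of order $|A|$. A smooth positive function $\Phi(x)$ of the spectrum is called {\em $\ep$-admissible} if
\be\label{adm}
\E\,\sup_{x_B}e^{-|x_B|}|\partial_A\Phi|\le N^{\ep-|A|/2}\,\E\Phi
\ee
for all large $N$, all $\P\in\cC$, all lists with $|A|\le20$ and all sets $B$ of at most four coordinates. The supremum is over the values of the coordinates in $B$.

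\begin{lemma}\label{admissible}
There are absolute constants $c_1,c_2\ge1$ such that the following holds for tame $f$ and $\delta\le\ep<1/100$.

(a) The function $e^{\tr f}$ is $c_1\delta$-admissible.

(b) Suppose that $\E e^{2\tr f}\le\exp(N^{\ep/2})(\E e^{\tr f})^2$ for all $\P\in\cC$. Let $q$ be a polynomial of degree at most $4$ with coefficients $O(N^\ep)$ and with $q\le CN^{4\ep}$. Then $\Phi=e^{\tr f+q(\xi)}$ is $c_2\ep$-admissible. Moreover $\P^f(|\xi|>N^{\ep/2})\to0$, and for each $k$
\be\label{outlier}
\E\left[|x|^k{\bf 1}_{\|H\|>K}\Phi\right]\le e^{-N/10}\,\E\Phi .
\ee
\end{lemma}
Proof: In (b) the Schwarz inequality gives $\P^f(\cdot)\le\exp(N^{\ep/2})\P(\cdot)^{1/2}$. With (\ref{tails}) this proves the statement about $\xi$. It follows that $\E\Phi\ge\exp(-CN^{3\ep})\E e^{\tr f}$, and then (\ref{outlier}) follows as well.

Put $\ep'=\delta$ in (a) and $\ep'=10\ep$ in (b). Let $\Omega$ be the event of Lemma \ref{resolvent} for $\ep'$, intersected in (b) with $\{|\xi|\le N^{\ep'}\}$. Then $\P^f(\Omega^c)\le2\exp(-N^{\ep'/2})$.

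Suppose that $x\in\Omega$ and that $x_B$ is given a new value of size at most $N^{\ep'}$. By the resolvent identity (\ref{Gbound}) still holds, and (\ref{mono}) extends it to
\[
\max|G_{ab}(E+iy)|\le C(1+N^{-1+3\ep'}/y)\log N\qquad(0<y\le1).
\]
By a dyadic partition of unity, $f$ is the sum of a function $f_*$ vanishing near $S$ and of $O(\log N)$ functions $f_\omega$. Each $f_\omega$ is supported in an interval of length $\omega\ge y_0$ inside $(-2,2)$ and satisfies $f_\omega^{(k)}=O(\omega^{-k}\log N)$. The Fourier transform of $f_*'$ has all absolute moments bounded, so Duhamel's formula gives $\partial_A\tr f_*=O(N^{-|A|/2})$ for $|A|\ge1$.

For the other pieces use $\partial_\alpha\tr f_\omega=\tr(f_\omega'(H)\partial_\alpha H)$, and write $f_\omega'(H)$ by the Helffer--Sj\"ostrand formula. We may choose an extension of $f_\omega'$ that is supported in a square of side $O(\omega)$ and has $\bar\partial$-derivative $O(|y|^{20}\omega^{-22}\log N)$. Then $\partial_A\tr f_\omega$ is $N^{-|A|/2}$ times a bounded number of integrals of products of $|A|$ entries of $G$. Therefore
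\[
|\partial_A\tr f|\le N^{|A|(5\ep'-1/2)} .
\]
Since $\partial_\alpha\xi=O(N^{\ep'-1})$ and $\partial_\alpha^2\xi=O(1/N)$, the derivatives of $q(\xi)$ satisfy the same bound with $5$ replaced by another absolute constant. In particular the change of $x_B$ multiplies $\Phi$ by $1+o(1)$. This gives the required bound for this part of (\ref{adm}).

For arbitrary $x$ and an arbitrary new value $x_B'$, (\ref{row}) shows that $|\partial_A\Phi|$ is at most $N^C(1+|x|+|x_B'|)^Ce^{\tr f(H(x))}$, times $\exp(CN^{4\ep})$ in (b). Hence both $\Omega^c$ and the values $|x_B'|>N^{\ep'}$ contribute less than any power of $N$ times $\E\Phi$.

\section{The Mean and the Distribution Function in the Gaussian Case}

In this section the underlying law is $\P_0$. The density of the eigenvalues is proportional to
\[
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_ie^{-\beta N\lambda_i^2/4}
\qquad\mbox{or}\qquad
\prod_{i<j}|\sigma_i^2-\sigma_j^2|^\beta\prod_i\sigma_i^{a}e^{-\beta N\sigma_i^2/2},
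\]
where $a=\beta(\nu+1)-1\ge0$. Let $\mu$ be the empirical probability measure of the $n$ eigenvalues, and let $m_N$ and $m$ be the Stieltjes transforms of $\mu$ and $\rho$.

For a function $\psi$, replaced by its odd part in case (b), let $\partial_\psi$ be the derivative in which each eigenvalue $\lambda$ moves with velocity $\psi(\lambda)$. Write $[\psi](x,x')=(\psi(x)-\psi(x'))/(x-x')$. Integration by parts gives the loop equation
\be\label{loop}
\E_0[\partial_\psi\Phi+A_\psi\Phi]=0,
\ee
\[
A_\psi=\frac{\beta Nn}{2}\left(\iint[\psi]\,d\mu\,d\mu-\int x\psi\,d\mu\right)
+N\int\left((1-\beta/2)\psi'+a'\psi/x\right)d\mu .
\]
Here $a'=0$ in case (a) and $a'=a-\beta/2$ in case (b). Norms $\|\cdot\|_2$ below are taken in $L^2(\P_0^f)$.

\begin{lemma}\label{local}
Let $f$ be mild and let $J\subset(-2,2)$ be a compact interval. Then
\be\label{mN}
\|m_N(z)-m(z)\|_2\le C\,\frac{\log(2+Ny)}{Ny}\qquad(z=E+iy,\ E\in J,\ 0<y\le1).
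\ee
If $u$ is supported in a subinterval of $J$ of length $\omega\ge1/N$, then
\be\label{piece}
\Big\|\tr u-n\int u\,d\rho\Big\|_2\le C(\|u\|_\infty+\omega^2\|u''\|_\infty)\log(2+N\omega).
\ee
\end{lemma}
Proof: Enlarge $J$ so that it contains a neighborhood of $S$. Let $k$ be the largest $L^2$ norm of the number of eigenvalues in an interval of length $1/N$ that meets $J$. Suppose first that $y\ge1/N$. Put $W=m_N^2+zm_N+1$, so that $|m_N|^2\le C(1+|W|)$.

Take $\psi=1/(x-z)$ and $\Phi=\overline We^{\tr f}$ in (\ref{loop}). We have $A_\psi=-\beta NnW/2+O(N|m_N|/y)$ and $|\partial_\psi\overline W|\le C(1+|m_N|)^2/y^2$. Hence
\[
\|W\|_2^2\le\frac{C}{Ny}\,\E_0^f\big[|W|(|m_N|+U)\big]+\frac{C}{(Ny)^2}(1+\|W\|_2),
\qquad U=y\int\frac{|f'(x)|}{|x-z|}\,d\mu .
\]
The part of $U$ coming from outside $J$ is bounded. Cutting $J$ into intervals of length $1/N$, we find
\[
\|U\|_2\le C+Cky\int_J\frac{dx}{|x-z|(r(x)+1/N)}\le C(1+k)\log(2+Ny).
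\]
It follows that $\|W\|_2\le C(1+k)\log(2+Ny)/(Ny)$. At $y=1/N$ this gives
\[
k^2\le C\sup_E\|m_N\|_2^2\le C(1+k),
\]
so $k$ is bounded. Now $W=(m_N-m)(m_N-1/m)$, and the second factor has imaginary part at least $c$. This proves (\ref{mN}) for $y\ge1/N$.

For $y<1/N$ use $|m_N(z)-m_N(z')|\le\Im m_N(z')/(Ny)$ with $z'=E+i/N$. Finally (\ref{piece}) follows from (\ref{mN}) and the Helffer--Sj\"ostrand formula, with the extension $u+iyu'$ cut off at $|y|\sim\omega$.

\begin{lemma}\label{apriori}
If $f$ is tame, then $\E_0e^{\tr f}/\E_0e^{\tr f^\circ}$ is bounded away from $0$ and $\infty$, and the $\P_0^f$-probability of an eigenvalue within $y_0$ of $S$ tends to zero. If $f$ is tame or mild, then
\be\label{second}
\E_0e^{2\tr f}\le\exp(C\log^3N)\,(\E_0e^{\tr f})^2 .
\ee
\end{lemma}
Proof: Let $E\in S$ and $\omega\le1/N$. Apply (\ref{loop}) with $\Phi=e^{\tr f^\circ}$ and
\[
\psi(x)=\arctan\big((x-E)/\omega\big)\,\chi(N(x-E)).
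\]
Then $\psi'\ge-CN$ everywhere, and $\psi'\ge1/(2\omega)$ for $|x-E|\le\omega$. The product form of the density shows that $A_\psi$ consists of the potential term, the sum of $\psi'$ over the particles, and divided differences $[\psi]$ with bounded nonnegative coefficients.

Put $M=1+|m_N(E+i/N)|$. At most $CM$ eigenvalues lie within $4K/N$ of $E$, and pairs of these contribute at least $-CNM^2$. If $x$ is in the support of $\psi$, the sum of $1/(x-\lambda)$ over the remaining eigenvalues is $O(NM)$. The potential term and $\tr(\psi f^{\circ\prime})$ are $O(NM)$. In case (b) the same holds at $-E$. By Lemma \ref{local} we conclude that
\be\label{wegner}
\E_0^{f^\circ}\#\{\lambda:|\lambda-E|\le\omega\}\le CN\omega .
\ee

Let $Z$ be the number of eigenvalues with $r(\lambda)\le C/N$. Choose a smooth bump function $b$ of width $O(1/N)$ around $S$ with $\tr b\ge Z$. The function $f^\circ+sb$ is mild for bounded $s$, so (\ref{piece}) bounds the derivative of $\log\E_0e^{\tr(f^\circ+sb)}$ in $s$. Thus every exponential moment of $Z$ under $\P_0^{f^\circ}$ is bounded.

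We always have $\tr(f-f^\circ)\le CZ$. By (\ref{wegner}) there is a fixed $w>0$ such that, with $\P_0^{f^\circ}$-probability at least $1/2$, $Z$ is bounded and no eigenvalue lies within $w/N$ of $S$. On that event $\tr(f-f^\circ)\ge-C$. This proves the first assertion and shows that $d\P_0^f/d\P_0^{f^\circ}$ is bounded in $L^2$. The second assertion now follows from (\ref{wegner}).

It remains to prove (\ref{second}) for mild $f$. Write $f=f_1+f_2$, where $f_1$ is mild and supported inside $(-2,2)$, and $f_2$ has bounded derivative. A dyadic partition and (\ref{piece}) give
\[
\E_0^{sf_1}\tr f_1=n\int f_1\,d\rho+O(\log^3N)\qquad(0\le s\le4).
\]
Integrating in $s$, we get $\log\E_0e^{4\tr f_1}\le4\E_0\tr f_1+C\log^3N$. Gaussian concentration gives $\log\E_0e^{4\tr f_2}\le4\E_0\tr f_2+C$. Now use the Schwarz inequality on the left side of (\ref{second}) and Jensen's inequality on the right.

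\medskip
Combine (\ref{second}) with Gaussian concentration, with (\ref{tails}), and with the classical estimate $\E_0\tr H^k=n\int x^kd\rho+O(1)$. For tame or mild $f$ we see that $\P_0^f(\|H\|>K)\le e^{-N/3}$, that $\mu\to\rho$ in $\P_0^f$-probability, and that for each $k$
\be\label{fluct}
\Big\|\tr(\chi x^k)-n\int x^k\,d\rho\Big\|_2\le C\log^2N .
\ee

For a polynomial $g$, even in case (b), define
\[
X_g=\tr\chi g-\E_0\tr\chi g,\qquad \psi_g=\frac2\beta\,\chi\sum_{k\ge1}\frac{\hat g_k}{k}\,C_k' .
\]
We need three elementary identities for the semicircle law:
\[
\iint[\psi]\,d\rho\,d\rho=\int x\psi\,d\rho,\qquad
2\int[C_k'](x,x')\,d\rho(x')-xC_k'(x)=-kC_k(x),
\]
\be\label{parts}
p\int\psi_gf'\,d\rho=-p\int f\,(\psi_g\rho)'\,dx=V(g,f).
\ee
Expand $A_{\psi_g}$ about $\mu=\rho$. On $\{\|H\|\le K\}$ the quadratic term is a finite sum of products of moments of $\mu-\rho$, so it is controlled by (\ref{fluct}). We obtain
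\be\label{linear}
N^{-1}A_{\psi_g}+X_g\to0\quad\mbox{in }L^1(\P_0^f).
\ee
No constant appears here because both terms have mean zero under $\P_0$.

\begin{theorem}\label{gauss}
Suppose that $f$ is tame, that $S$ does not depend on $N$, and that $f\to F$ locally uniformly off $S$. Then for every polynomial $g$ as above
\[
\E_0^fe^{X_g}\longrightarrow\exp\left\{V(g,F)+\tfrac12V(g,g)\right\}.
\]
\end{theorem}
Proof: It is enough to show that
\be\label{mean}
\E_0^fX_g\to V(g,F).
\ee
Indeed, we can then replace $f$ by $f+s\chi g$ and integrate over $0\le s\le1$; the means are monotone in $s$, so the convergence is dominated.

Write $\psi=\psi_g$. By (\ref{loop}) and (\ref{linear}), $\E_0^fX_g=N^{-1}\E_0^f\tr(\psi f')+o(1)$. If $\psi$ vanishes on $S$, then $\psi f'$ is bounded, and (\ref{mean}) follows from $\mu\to\rho$ and (\ref{parts}).

In general we let the singularities move. Let $\Theta_s$ be the flow of the vector field $\psi/N$, fix a real number $T$, and put $f_s=f\circ\Theta_{T-s}$. Then $f_T=f$ and $\partial_sf_s=-\psi f_s'/N$. Apply (\ref{loop}) and (\ref{linear}) to the tame function $f_s+s\chi g$. The singular terms cancel, and we find
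\[
\frac{d}{ds}\log\E_0e^{\tr f_s+sX_g}=sV(g,g)+o(1).
\]
By (\ref{parts}), $n\int(f_0-f)\,d\rho\to TV(g,F)$. With the notation $\Lambda(f)=\log\E_0e^{\tr f}-n\int f\,d\rho$, we therefore have
\be\label{laplace}
\log\E_0^fe^{TX_g}=TV(g,F)+\tfrac12T^2V(g,g)+\Lambda(f\circ\Theta_T)-\Lambda(f)+o(1).
\ee

Let $\ell=2+|T|\max_S|\psi|$. We claim that
\be\label{logbound}
\limsup_{N\to\infty}|\Lambda(f\circ\Theta_T)-\Lambda(f)|\le C\log^3\ell,
\ee
with $C$ independent of $g$ and $T$. For large $N$, composition with $\Theta_T$ at most doubles the constants in the definition of tameness. By Lemma \ref{apriori}, and since $n\int|f-f^\circ|\,d\rho=O(1)$, we may replace $f$ by $f^\circ$.

Put $u=f^\circ\circ\Theta_T-f^\circ$. The functions $f^\circ+tu$, $0\le t\le1$, are mild for the set $S\cup\Theta_T^{-1}S$. The difference in (\ref{logbound}) is the integral over $t$ of the mean of $\tr u-n\int u\,d\rho$ under the corresponding measures. Split $u$ dyadically and consider three regions.
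\begin{itemize}
\item Within $4\ell/N$ of $S$ there are $O(\log\ell)$ pieces, and by (\ref{piece}) each contributes $O(\log^2\ell)$.
\item At a distance $\omega$ from $S$, between $4\ell/N$ and a small constant, we have $|u|+\omega^2|u''|\le C\ell/(N\omega)+C_{g,T}/N$. These pieces contribute $O(\log\ell)+o(1)$ in all.
\item The remaining piece is $1/N$ times a bounded Lipschitz function, so it contributes $o(1)$.
\end{itemize}
This proves (\ref{logbound}). Applying Jensen's inequality in (\ref{laplace}), with both signs of $T$, we get for every $T>0$
\be\label{jensen}
\limsup|\E_0^fX_g-V(g,F)|\le\tfrac12TV(g,g)+CT^{-1}\log^3\big(2+T\max_S|\psi_g|\big).
\ee

Finally, the values of $\psi_g$ on $S$ can be reproduced by a polynomial $\tilde g$ with $V(\tilde g,\tilde g)$ as small as we like. To see this, write the points of $S$ (only the positive ones in case (b)) as $2\cos t_j$. We have $C_k'(2\cos t)=k\sin kt/\sin t$, and
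\[
\sum_k\frac1k\Big(\sum_jc_j\sin kt_j\Big)^2=\infty
\]
unless all $c_j$ vanish. This remains true in case (b), where $k$ is even and $0<t_j<\pi/2$. So no nonzero linear functional is bounded on the symmetric convex set of vectors $(\psi_{\tilde g}(2\cos t_j))_j$ with $V(\tilde g,\tilde g)\le T^{-2}$. That set is therefore the whole space.

Choose such a $\tilde g$ with $\psi_{\tilde g}=\psi_g$ on $S$. We already know (\ref{mean}) for $g-\tilde g$. Apply (\ref{jensen}) to $\tilde g$ and let $T\to\infty$. This proves (\ref{mean}).

\medskip
We need a finer statement for $\xi$. Let $\varphi_v$ be the centered normal density of variance $v$. Fix $0<\ep<1/100$ and put $\vartheta(t)=\exp(-(t/N^\ep)^4)$.

\begin{lemma}\label{radial}
Let $f$ be as in Theorem \ref{gauss}, and suppose that $v_N\ge N^{-\ep}$ and $v_N\to v\in[0,\infty)$. Then
\[
\E_0^f\left[\vartheta(\xi)\frac{\varphi_{v_N}(\xi)}{\varphi_1(\xi)}\right]\longrightarrow\exp\left\{\frac{2p}{\beta}(v-1)\hat F_2^2\right\}.
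\]
\end{lemma}
Proof: By Theorem \ref{gauss} with $g$ a multiple of $C_2$, the limiting law of $\xi$ is normal with variance $1$ and mean $s_0=(4p/\beta)^{1/2}\hat F_2$. The proposed limit is $\int\varphi_v(t)e^{s_0t-s_0^2/2}dt$.

If $v>0$ we only need uniform integrability. For $|s|\le N^{1/4}$ a change of scale gives
\[
\E_0e^{s\xi+\tr f}=e^{s^2/2+o(1)}\,\E_0e^{\tr f(\tau\,\cdot)},\qquad\tau=1+O(|s|/N).
\]
By Lemma \ref{apriori} we may replace $f$ by $f^\circ$ in the last expectation at the cost of a bounded factor. Its logarithmic derivative in $\tau$ is then the mean of $\tr u$, where $u(x)=xf^{\circ\prime}(\tau x)$. Integration by parts gives $n\int u\,d\rho=O(N)$. By (\ref{piece}) the mean differs from this by at most $CN+C\sum\omega^{-1}\log(2+N\omega)=O(N)$, the sum being over dyadic $\omega\ge1/N$. Hence
\[
\E_0^fe^{s\xi}\le Ce^{s^2/2+C|s|}\qquad(|s|\le N^{1/4}).
\]
The function being integrated is at most $Ce^{(1/2-c)\xi^2}$, and it is bounded for $|\xi|\ge N^{2\ep}$. So it is uniformly integrable.

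If $v=0$, it suffices to show that $\E_0^f\varphi_w(\xi)\to\varphi_1(s_0)$, where $w=v_N/(1-v_N)$. By the last step of the preceding proof there is a $g$ with $\psi_g=0$ on $S$ and $V(g,C_2)\ne0$. Fix $\sigma>0$ and put $k(t)=\int_{-\infty}^t(\varphi_w-\varphi_\sigma)$, so that $|k|\le1$ and $|k'|\le CN^{\ep/2}$.

Use (\ref{loop}) with $\psi_g$ and $\Phi=k(\xi)e^{\tr f}$. By (\ref{fluct}), $N^{-1}\partial_{\psi_g}\xi$ is within $O(N^{-1}\log^2N)$, in mean, of a number with a nonzero limit. Also $N^{-1}\tr(\psi_gf')$ is bounded, and $X_g$ is bounded in $L^2$ by Theorem \ref{gauss}. Thus (\ref{linear}) gives
\[
|\E_0^f\varphi_w(\xi)-\E_0^f\varphi_\sigma(\xi)|\le C\|k(\xi)\|_2+o(1).
\]
The upper limit of $\|k(\xi)\|_2$ tends to zero with $\sigma$, because the limiting law of $\xi$ has no atom. Let $N\to\infty$ and then $\sigma\to0$.

\section{The General Case}

We now return to laws in $\cC$. In the next four lemmas $\Phi$ is $\ep$-admissible with $\ep<1/10$, and $O_*(t)$ denotes a quantity bounded by $CN^\ep\,t\,\E\Phi$.

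\begin{lemma}\label{expand}
Let $B$ be a set of at most four coordinates and let $\varsigma$ be a signed measure on $\R^B$ with $\int e^{2|x|}d|\varsigma|\le C$. Define $c_j$ by the formal identity $\sum c_jt^j=\int e^{t\cdot x}d\varsigma/\E e^{t\cdot x_B}$, where $j$ is a multi-index. If $|A|+J<20$, then
\[
\E\int\partial_A\Phi\;d\varsigma(x_B)=\sum_{|j|\le J}c_j\,\E\,\partial^j\partial_A\Phi+O_*(N^{-(|A|+J+1)/2}).
\]
\end{lemma}
Proof: Freeze the coordinates outside $B$. If $\partial_A\Phi$ is replaced by its Taylor polynomial of degree $J$ at $x_B=0$, the identity is exact by the definition of the $c_j$. The Taylor remainder and its derivatives of order at most $J$ are bounded by
\[
Ce^{2|x_B|}\sum_{|j|=J+1}\sup_{x_B}e^{-|x_B|}|\partial^j\partial_A\Phi| .
\]
The last sum does not depend on $x_B$, and (\ref{adm}) applies to it.

\medskip
Call a list of coordinates {\em odd} if some vertex belongs to an odd number of its members, loops not being counted.

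\begin{lemma}\label{odd}
Let $|A|\le4$.

(a) If $\P,\P'\in\cC$ differ only in the laws of the coordinates at four given vertices, then $\E'\partial_A\Phi=\E\partial_A\Phi+O_*(N^{-(|A|+1)/2})$.

(b) If $A$ is odd, then $\E\partial_A\Phi=O_*(N^{-(|A|+3)/2})$.
\end{lemma}
Proof: Change the $O(N)$ laws one at a time, using Lemma \ref{expand} with $J=2$. The first two moments agree, so each change costs $O_*(N^{-(|A|+3)/2})$. The case of the empty list shows that $\E\Phi$ stays within a factor $1+o(1)$ during the process. This proves (a).

For (b), let $a$ be a vertex at which $A$ is odd. Changing the signs of the non-loop coordinates at $a$ preserves the spectrum and changes the sign of $\partial_A\Phi$. Reverse the laws of these coordinates one at a time, now with $J=4$. The even moments do not change, and among the coefficients of orders $1$ to $4$ only the third can be nonzero. Hence
\[
|\E\partial_A\Phi|\le C\sum_\alpha|\E_\alpha\partial_\alpha^3\partial_A\Phi|+O_*(N^{-(|A|+3)/2}),
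\]
where $\alpha$ runs over these coordinates and $\E_\alpha$ refers to an intermediate law in $\cC$.

For all but boundedly many $\alpha$ the new list is odd at the other end of $\alpha$. The exceptional terms are $O_*(N^{-(|A|+3)/2})$. So if the bound $O_*(N^{-(k+s)/2})$ is known for odd lists of length $k=|A|+3$, with $s\le2$, then the bound $O_*(N^{-(|A|+s+1)/2})$ holds for $A$. The case $s=0$ is (\ref{adm}). Three steps, involving lists of length at most $15$, prove (b).

\medskip
Given $\P\in\cC$, let $\P_t$, $0\le t\le1$, be the law under which each coordinate independently has its $\P$-law with probability $t$ and is standard Gaussian otherwise. Then $\P_t\in\cC$. Let $\kappa_\alpha=\E x_\alpha^4-3$.

\begin{lemma}\label{path}
With the error measured against $\E_t\Phi$,
\[
\frac{d}{dt}\E_t\Phi=\frac1{24}\sum_\alpha\kappa_\alpha\E_t\partial_\alpha^4\Phi+O_*(N^{-1/2}).
\]
In particular $|\frac{d}{dt}\log\E_t\Phi|\le CN^\ep$.
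\end{lemma}
Proof: The derivative is a sum over $\alpha$ of the expressions in Lemma \ref{expand}, with $\varsigma$ the difference of the two laws of $x_\alpha$. Take $J=4$. The coefficients of orders $0$, $1$ and $2$ vanish, and the coefficient of order $4$ is $\kappa_\alpha/24$. The terms of third order are $O_*(N^{-3})$ on edges, by Lemma \ref{odd}, and $O_*(N^{-3/2})$ on loops.

\medskip
From now on all the $\kappa_\alpha$ are equal to $\kappa$. Put
\[
v_t=1+\frac{t\kappa}2,\qquad b_t=\frac{p\kappa t}\beta,\qquad \zeta=\tr C_4-\E_0\tr C_4 .
\]
Since $\kappa\ge-2$ we have $v_t\ge1-t$. The next lemma is the main identity. It converts fourth derivatives of an arbitrary admissible weight into multiplication by two statistics.

\begin{lemma}\label{score}
For $0\le t<1$,
\[
\sum_\alpha\E_t\partial_\alpha^4\Phi=\frac6{v_t^2}\,\E_t[(\xi^2-v_t)\Phi]+3\,\E_t[(\zeta-b_t)\Phi]+O_*\big((1+v_t^{-2})N^{-1/2}\big).
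\]
\end{lemma}
Proof: We drop the subscript $t$. Call four distinct vertices $(1,2,3,4)$ a cycle if $12,23,34,41$ are edges. There are $pN^4+O(N^3)$ cycles. Let $Z$ be the $2\times2$ block of $\sqrt{\beta N}H$ with rows $1,3$ and columns $2,4$, and let
\[
Q=\Re\big(Z_{12}\overline{Z_{32}}Z_{34}\overline{Z_{14}}\big).
\]
This is a sum of $\beta^3$ monomials with coefficients $\pm1$, each a product of four distinct coordinates.

Suppose for the moment that all coordinates at the four vertices are Gaussian. The law is then invariant under orthogonal ($\beta=1$) or unitary ($\beta=2$) transformations acting separately on $\{1,3\}$ and $\{2,4\}$. So the expected fourth derivative of $\Phi$ in the direction of a block $Z$ is a quartic polynomial that depends only on the singular values of $Z$. It must have the form
\[
a_1\tr(ZZ^*)^2+a_2(\tr ZZ^*)^2 .
\]
Let $\alpha$ be a coordinate on the edge $12$ and $\alpha'$ one on the edge $34$. The part of $\tr(ZZ^*)^2$ that involves all four entries is $4Q$. Comparing coefficients, we find
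\[
\E\partial_\alpha^4\Phi=a_1+a_2,\qquad 6\,\E\partial_\alpha^2\partial_{\alpha'}^2\Phi=2a_2,\qquad 24\,\E Q(\partial)\Phi=4\beta^3a_1 .
\]
By Lemma \ref{odd}(a), it follows that under the original law
\be\label{wick}
\E\partial_\alpha^4\Phi=3\,\E\partial_\alpha^2\partial_{\alpha'}^2\Phi+6\beta^{-3}\E Q(\partial)\Phi+O_*(N^{-5/2}).
\ee

Lemma \ref{expand} gives $\E[Q\Phi]=\E Q(\partial)\Phi+O_*(N^{-5/2})$. Let $\zeta^\circ$ be the sum of $H_{12}H_{23}H_{34}H_{41}$ over all cycles, so that $\zeta^\circ=(\beta N)^{-2}\sum Q$. Let $D$ be the average of $\E\partial_\alpha^2\partial_{\alpha'}^2\Phi$ over pairs of coordinates on disjoint edges. Average (\ref{wick}) over cycles and coordinates and multiply by $d$. The loops are negligible, and we get
\be\label{summed}
\sum_\alpha\E\partial_\alpha^4\Phi=3dD+3\,\E[\zeta^\circ\Phi]+O_*(N^{-1/2}).
\ee

To identify $D$, put $y_\alpha=x_\alpha^2-1$. The series for the measure $y_\alpha\,d\P$ in Lemma \ref{expand} begins $(\E x_\alpha^3)s+vs^2$. Lemmas \ref{expand} and \ref{odd}(b) therefore give the following estimates, in which $\alpha\neq\alpha'$.
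\begin{enumerate}
\item[(1)] On disjoint edges, $\E[y_\alpha y_{\alpha'}\Phi]=v^2\E\partial_\alpha^2\partial_{\alpha'}^2\Phi+O_*(N^{-5/2})$. Indeed, every other term of order at most four has an odd list.
\item[(2)] Unless $\alpha,\alpha'$ are both loops or lie on the same edge, $\E[y_\alpha y_{\alpha'}\Phi]=O_*(N^{-3/2})$. Indeed, the only term of order two has an odd list.
\item[(3)] If $R$ is a fixed polynomial in at most four coordinates, then $\E[(R-\E R)\Phi]=O_*(N^{-1/2})$.
\end{enumerate}
Expand $\xi^2=(2d)^{-1}\sum y_\alpha y_{\alpha'}$. Use (1) for disjoint edges, (2) for the $O(N^3)$ other pairs to which it applies, and (3) for the remaining $O(N^2)$ terms. Since $\E y_\alpha^2=2v$, the result is
\[
\E[(\xi^2-v)\Phi]=\tfrac12dv^2D+O_*(N^{-1/2}).
\]

It remains to compare $\zeta^\circ$ with $\zeta$. We have $C_4(x)=x^4-4x^2+2$. Put $r_a=\sum_{b\ne a}|H_{ab}|^2$. Sorting the closed walks of length four gives
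\[
\zeta-\zeta^\circ=2\sum_a(r_a-1)^2-\sum_{a\ne b}|H_{ab}|^4-4\sum_aH_{aa}^2+{\cal L}+\mbox{constant},
\]
where $\cal L$ is the sum over walks that use a loop. Here $r_a-1$ is $(\beta N)^{-1}$ times a sum of $O(N)$ variables $y_\alpha$, plus a constant of size $O(1/N)$.

Subtract the mean from each term, multiply by $\Phi$ and take expectations. The first three sums give $O_*(N^{-1/2})$, by (2) and (3). The same is true of the walks in $\cal L$ that visit at most two vertices. Each of the other $O(N^3)$ walks in $\cal L$ is $N^{-2}$ times a combination of products of four distinct coordinates, and gives $O_*(N^{-4})$.

Finally $\E\zeta^\circ=0$. The only walks that contribute to $\E\zeta$ are those using one edge or loop four times, so $\E\zeta=b_t+O(1/N)$. Thus $\E[\zeta^\circ\Phi]=\E[(\zeta-b_t)\Phi]+O_*(N^{-1/2})$, and (\ref{summed}) proves the lemma.

\medskip
We now fix the constants. Put $\ep=3c_1\delta$, and take $\delta$ so small that $c_2\ep<1/100$.

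\begin{theorem}\label{tame}
Let $f$ be as in Theorem \ref{gauss}, and let $\P\in\cC$ have $\kappa_\alpha=\kappa$ for all $\alpha$. Then
\[
\frac{\E e^{\tr f}}{\E_0e^{\tr f}}\longrightarrow\exp\left\{\frac{p\kappa}{\beta}\left(\hat F_2^2+\hat F_4\right)\right\}.
\]
\end{theorem}
Proof: By Lemmas \ref{admissible}(a) and \ref{path}, for every tame $h$ and every law in $\cC$,
\be\label{crude}
\Big|\frac{d}{dt}\log\E_te^{\tr h}\Big|\le CN^{\ep/3}.
\ee
Apply this to $h$ and $2h$ and use (\ref{second}). We see that every tame function satisfies the hypothesis of Lemma \ref{admissible}(b).

Let $t_*=1-N^{-\ep}$, so that $v_t\ge N^{-\ep}$ for $t\le t_*$. By (\ref{crude}), and since $|\xi|\le N^{\ep/2}$ with weighted probability tending to one,
\be\label{start}
\E e^{\tr f}\sim\E_{t_*}e^{\tr f}\sim\E_{t_*}\big[e^{\tr f}\vartheta(\xi)\big].
\ee

Put $V_4=V(C_4,C_4)=8p/\beta$ and $\pi_t(\xi,\zeta)=\varphi_{v_t}(\xi)\varphi_{V_4}(\zeta-b_t)$. Then
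\[
\partial_t\log\pi_t=\frac\kappa{4v_t^2}(\xi^2-v_t)+\frac\kappa8(\zeta-b_t),
\]
which is $\kappa/24$ times the multiplier in Lemma \ref{score}. For $0\le t\le t_*$ define
\[
\Phi_t=e^{\tr f}\,\vartheta(\xi)\,\frac{\pi_{t_*}(\xi,X_{C_4})}{\pi_t(\xi,X_{C_4})}.
\]
Up to a constant factor, $\Phi_t=e^{\tr h_t+q_t(\xi)}$ with
\[
h_t=f+\frac{b_{t_*}-b_t}{V_4}\,\chi C_4,\qquad
q_t(\xi)=-\frac{\xi^4}{N^{4\ep}}+\frac{\xi^2}2\left(\frac1{v_t}-\frac1{v_{t_*}}\right).
\]
The coefficient of $\xi^2$ lies between $-N^\ep/2$ and $1/2$. So Lemma \ref{admissible}(b) applies, uniformly in $t$.

Differentiate $\E_t\Phi_t$. By Lemmas \ref{path} and \ref{score}, the derivative of the law inserts the factor $\partial_t\log\pi_t(\xi,\zeta)$. The derivative of $\Phi_t$ inserts the factor $-\partial_t\log\pi_t(\xi,X_{C_4})$. On $\{\|H\|\le K\}$ the variables $\zeta$ and $X_{C_4}$ differ by an exponentially small constant, and the complement is negligible by (\ref{outlier}). Hence
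\[
\frac{d}{dt}\log\E_t\Phi_t=O(N^{c_2\ep+2\ep-1/2}).
\]
Together with (\ref{start}) this gives $\E e^{\tr f}\sim\E_0\Phi_0$. Now
\[
\frac{\E_0\Phi_0}{\E_0e^{\tr f}}=
\E_0^f\exp\left\{\frac{b_{t_*}X_{C_4}}{V_4}-\frac{b_{t_*}^2}{2V_4}\right\}\cdot
\E_0^{h_0}\left[\vartheta(\xi)\frac{\varphi_{v_{t_*}}(\xi)}{\varphi_1(\xi)}\right].
\]
The first factor tends to $\exp(b_1\hat F_4)$ by Theorem \ref{gauss}. Here we use that the convergence of Laplace transforms is locally uniform in the parameter. The limit of $h_0$ has the same second coefficient as $F$, so by Lemma \ref{radial} the second factor tends to $\exp(p\kappa\hat F_2^2/\beta)$. This proves the theorem.

\medskip
It remains to remove the smoothing. We also allow a term that lives near the hard edge, of the kind considered in \cite{B}.

\begin{theorem}\label{final}
Suppose that the coordinates are independent, with mean $0$, variance $1$, fourth moment $3+\kappa$ and $\E\exp(x_\alpha^2/L^2)\le2$ for a fixed $L$. Let $u\in C_c^\infty(\R)$ be real, let $\gamma_j\ge0$, and let the $\theta_j$ be real.

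(a) Let $\lambda_i$ be the eigenvalues of the Wigner matrix $H$, and let $F$ be given by (\ref{symbol}) with distinct $E_j\in(-2,2)$. Then (\ref{main}) holds.

(b) Let $x_i$ be the eigenvalues of the positive matrix $YY^*$, and let
\[
\phi(x)=u(x)+\gamma_0\log x+\sum_{j=1}^m\left(\gamma_j\log|x-E_j|+\theta_j{\bf 1}_{x<E_j}\right)
\]
with distinct $E_j\in(0,4)$. Let $w\in C_c^\infty(\R)$ be real and even, let $1\le\alpha=o(N)$, and put ${\cal S}=\sum_i\big(\phi(x_i)+w(2N\sqrt{x_i}/\alpha)\big)$. Then
\[
\frac{\E e^{\cal S}}{\E_0e^{\cal S}}\longrightarrow\exp\left\{\frac\kappa\beta\left(\frac{\phi_1^2}2+\phi_2\right)\right\},\qquad
\phi_k=\frac1\pi\int_0^\pi\phi(2+2\cos t)\cos kt\,dt .
\]
\end{theorem}
Proof: In (a) put $F_N=F$. In (b) put $F(s)=\phi(s^2)/2$ and $F_N(s)=F(s)+w(2Ns/\alpha)/2$, so that ${\cal S}=\tr F_N$ and $\hat F_{2k}=\phi_k/2$. Let $S$ consist of $0$ and the singular points of $F$.

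Near a point $E\in S$ we have $F_N(x)=\gamma\log|x-E|+O(1)$ with $\gamma\ge0$. Using a cutoff supported in $|x-E|\le y_0/2$, interpolate smoothly between $F_N$ and the constant $\gamma\log y_0+C$. For large $C$ this produces a smooth function $f\ge F_N$. It is tame, with $f^\circ$ obtained by the same construction at the scale $1/N$.

Let $b\ge0$ be a smooth bump function of width $y_0$ that equals $1$ for $r(x)\le y_0/2$ and vanishes for $r(x)\ge y_0$. Then $f-b$ is also tame, and both $f$ and $f-b$ tend to $F$ off $S$. Since $f=F_N$ wherever $b\ne1$,
\be\label{sandwich}
0\le e^{\tr f}-e^{\tr F_N}\le2\big(e^{\tr f}-e^{\tr(f-b)}\big).
\ee
Lemma \ref{apriori} gives $\E_0e^{\tr(f-b)}\sim\E_0e^{\tr f}$. Theorem \ref{tame}, applied to both functions, then gives $\E e^{\tr(f-b)}\sim\E e^{\tr f}$. By (\ref{sandwich}) we may replace $F_N$ by $f$ under both laws, and Theorem \ref{tame} completes the proof.

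\medskip
We end with three special cases. First take $F=\gamma\log|x-E|$, for which $\hat F_k=-\gamma C_k(E)/(2k)$. Krasovsky's theorem \cite{K} is the formula below with $\kappa=0$ and Gaussian entries. So for complex Wigner matrices, every $\gamma>0$ and $|E|<2$,
\begin{align*}
\E|\det(H-E)|^\gamma\sim{}&\frac{{\rm G}(1+\gamma/2)^2}{{\rm G}(1+\gamma)}\left(N\sqrt{4-E^2}\right)^{\gamma^2/4}e^{\gamma N(E^2-2)/4}\\
&\times\exp\left\{\frac{\kappa\gamma^2}{32}(E^2-2)^2-\frac{\kappa\gamma}{16}(E^4-4E^2+2)\right\},
\end{align*}
where ${\rm G}$ is the Barnes function. For $\gamma=2$ the last factor is $e^{\kappa/4}$, as found in \cite{GK}.

Next take $\phi=0$ in part (b). The hard edge statistic of \cite{B} then has the same Laplace transform as in the Laguerre ensemble, up to a factor $1+o(1)$. This holds for every $\kappa$, whether $\alpha$ is fixed or grows with $N$.

Finally take $\nu=0$, $w=0$ and $\phi=(\gamma/2)\log x$, so that $\phi_1=\gamma/2$ and $\phi_2=-\gamma/4$. The absolute determinant of a real Gaussian matrix is a product of independent chi variables. Hence, if $M_N$ is an $N\times N$ matrix of independent, identically distributed, real sub-Gaussian entries with mean $0$, variance $1$ and fourth cumulant $\kappa$, then for every $\gamma>0$
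\[
\E|\det M_N|^\gamma\sim e^{\kappa\gamma(\gamma-2)/8}\prod_{k=1}^N2^{\gamma/2}\,\frac{\Gamma((k+\gamma)/2)}{\Gamma(k/2)} .
\]
For $\gamma=4$ and $\gamma=6$ this agrees with \cite{NRR,BLP}. For random signs $\kappa=-2$, and $\gamma=1$ gives
\[
\E|\det M_N|\sim\sqrt2\,e^{1/4}\,(N/e)^{N/2}.
\]

\begin{thebibliography}{99}
\bibitem{B} E.~L. Basor, Distribution functions for random variables for ensembles of positive Hermitian matrices, Comm. Math. Phys. 188 (1997).
\bibitem{BE} E.~L. Basor and T. Ehrhardt, Asymptotics of determinants of Bessel operators, Comm. Math. Phys. 234 (2003).
\bibitem{BLP} D. Beck, Z. Lv and A. Potechin, The sixth moment of random determinants, J. Integer Seq. 26 (2023).
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, Transport maps for $\beta$-matrix models and universality, Comm. Math. Phys. 338 (2015).
\bibitem{BBM} G. Ben Arous, P. Bourgade and B. McKenna, Exponential growth of random determinants beyond invariance, Probab. Math. Phys. 3 (2022).
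\bibitem{BWW} N. Berestycki, C. Webb and M.~D. Wong, Random Hermitian matrices and Gaussian multiplicative chaos, Probab. Theory Related Fields 172 (2018).
\bibitem{BEYY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau and J. Yin, Fixed energy universality for generalized Wigner matrices, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BLZ} P. Bourgade, P. Lopatto and O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, Geom. Funct. Anal. 35 (2025).
\bibitem{BM} P. Bourgade and K. Mody, Gaussian fluctuations of the determinant of Wigner matrices, Electron. J. Probab. 24 (2019).
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, Comm. Math. Phys. 390 (2022).
\bibitem{C} C. Charlier, Asymptotics of Hankel determinants with a one-cut regular potential and Fisher--Hartwig singularities, Int. Math. Res. Not. (2019).
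\bibitem{CG} C. Charlier and R. Gharakhloo, Asymptotics of Hankel determinants with a Laguerre-type or Jacobi-type potential and Fisher--Hartwig singularities, Adv. Math. 383 (2021).
\bibitem{CMNN} R. Chhaibi, P.-L. M\'eliot, J. Najnudel and A. Nikeghbali, Fisher--Hartwig asymptotics and critical moments for the circular beta ensemble, arXiv:2611.02205.
\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau and J. Yin, Bulk universality for generalized Wigner matrices, Probab. Theory Related Fields 154 (2012).
\bibitem{GK} F. G\"otze and H. K\"osters, On the second-order correlation function of the characteristic polynomial of a Hermitian Wigner matrix, Comm. Math. Phys. 285 (2009).
\bibitem{J} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998).
\bibitem{Ko} H. K\"osters, On the second-order correlation function of the characteristic polynomial of a real symmetric Wigner matrix, Electron. Commun. Probab. 13 (2008).
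\bibitem{K} I.~V. Krasovsky, Correlations of the characteristic polynomials in the Gaussian unitary ensemble or a singular Hankel determinant, Duke Math. J. 139 (2007).
\bibitem{LP} A. Lytova and L. Pastur, Central limit theorem for linear eigenvalue statistics of random matrices with independent entries, Ann. Probab. 37 (2009).
\bibitem{NV} H. Nguyen and V. Vu, Random matrices: law of the determinant, Ann. Probab. 42 (2014).
\bibitem{NRR} H. Nyquist, S.~O. Rice and J. Riordan, The distribution of random determinants, Quart. Appl. Math. 12 (1954).
\bibitem{SX} K. Schnelli and Y. Xu, Convergence rate to the Tracy--Widom laws for the largest eigenvalue of Wigner matrices, Comm. Math. Phys. 393 (2022).
\bibitem{S1} T. Shcherbina, On the correlation function of the characteristic polynomials of the Hermitian Wigner ensemble, Comm. Math. Phys. 308 (2011).
\bibitem{S2} T. Shcherbina, On the correlation functions of the characteristic polynomials of the Hermitian sample covariance matrices, Probab. Theory Related Fields 156 (2013).
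\bibitem{TV} T. Tao and V. Vu, Random matrices: universality of local eigenvalue statistics, Acta Math. 206 (2011).
\bibitem{V} R. Vershynin, High-Dimensional Probability, Cambridge University Press, 2018.
\end{thebibliography}

\end{document}
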